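\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\cn}{\operatorname{cn}}
\newcommand{\dn}{\operatorname{dn}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Exact solution of ring patterns with umbilics]{Hyperbolic ring patterns with umbilics: exact solution and the Andrews--Baxter--Forrester model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study infinite orthogonal ring patterns in the hyperbolic plane with finitely many umbilics, placed on a mirror line. Such a pattern fills an ideal polygon. We prove that the polygon is given by a closed system of integral equations, for every thickness of the rings and every spacing of the umbilics. For two umbilics, one of them simple, the spectral data of the pattern are the normalized Perron--Frobenius eigenvalues of the transfer matrices of the Andrews--Baxter--Forrester model. This is an ODE/IM correspondence that holds exactly at finite lattice size. The same method proves the thermodynamic Bethe ansatz equations for harmonic maps whose Hopf differential is a real polynomial with simple real zeros. The discrete polygons converge to the smooth ones.
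\end{abstract}
\maketitle

\section{Introduction}

Orthogonal ring patterns in the hyperbolic plane were introduced by Bobenko \cite{B}. They discretize harmonic maps and are the Gauss maps of discrete spacelike cmc surfaces \cite{BHS}. Their radii minimize a convex functional and satisfy a reduction of the integrable Q4 equation. Bobenko proposed them as the basis of an integrable model of strings in $AdS_3$. Later work treats the approximation of smooth solutions \cite{Bu} and spherical patterns on surfaces \cite{XX}. The question addressed here is whether integrability actually solves a global problem for these patterns.

The smooth theory shows which problem to ask. A harmonic diffeomorphism from $\C$ into the hyperbolic plane with polynomial Hopf differential has an ideal polygon as its image \cite{HTTW}. Computing the polygon from the polynomial is the central step in the problem of strings in $AdS_3$ bounded by a null polygon \cite{AM}. Gaiotto, Moore and Neitzke \cite{GMN} and Alday, Maldacena, Sever and Vieira \cite{AMSV} derived an answer in terms of the thermodynamic Bethe ansatz (TBA). The derivation assumes that certain Wronskians have no zeros in a strip. Its predictions were tested numerically in \cite{DN}. The same equations describe ground states of quantum field theories. This coincidence is an instance of the ODE/IM correspondence \cite{DT,BLZ,LZ}, which relates classical differential equations to \emph{scaling limits} of solvable lattice models.

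We show that for ring patterns no limit is needed. In Section~\ref{sec:patterns} we consider patterns with umbilics on a mirror line, at consecutive lattice distances $N_1,\dots,N_k$. There is exactly one such pattern for each thickness parameter $q\in(0,1)$, and it fills an ideal $(k+3)$-gon. Sections~\ref{sec:lax} and \ref{sec:T} attach to it functions $W_1,\dots,W_k$ of a spectral parameter. Our first main result, Theorem~\ref{thm:main}, identifies them with the unique positive solution of
\begin{equation}\label{eq:TBA}
\begin{gathered}
\log W_s(x)=\frac1{2\pi}\int_0^{2K}\dn(x-y)\log\bigl(1+Y_s(y)\bigr)\,dy,\\
Y_s=\Bigl(\frac{1-\dn}{1+\dn}\Bigr)^{N_s/2}W_{s-1}W_{s+1},\qquad W_0=W_{k+1}=1,
\end{gathered}
\end{equation}
and reads off the polygon from the numbers $Y_s(K)$.

The second main result, Theorem~\ref{thm:ABF}, concerns the distances $(N,0,\dots,0)$. In this case the $W_s$ are normalized eigenvalues of the transfer matrices of the Andrews--Baxter--Forrester (ABF) model \cite{ABF}. The polygon has one more vertex than the model has heights. The distance $N$ is the length of a row, and the thickness of the rings determines the temperature. This differs from the known relation between Q4 and statistical mechanics \cite{BS}, where Q4 arises as a quasi-classical limit. Integral equations for the ABF eigenvalues were derived in \cite{KP,PCA} under hypotheses on their zeros. For the largest eigenvalue we prove these hypotheses along the way. Section~\ref{sec:smooth} proves the smooth TBA equations for real polynomials with simple real zeros, and the convergence of the polygons.

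Several ingredients come from earlier work. The Lax matrices are a form of the known ones for Q4 \cite{Ni,AS}, written with Baxter's intertwining vectors \cite{Ba}. Obtaining functional equations from Pl\"ucker relations between decaying solutions follows \cite{DT,GMN,AMSV}. Solving TBA equations by contraction is treated in \cite{HR}. The essential step here is to exclude zeros, which we do by deforming each problem to one that can be computed. This step uses the positivity that comes with the mirror symmetry. Umbilics in general position are not covered.

\section{Ring patterns with umbilics}\label{sec:patterns}

Fix $q\in(0,1)$. All Jacobi functions have modulus $q$ and quarter periods $K$, $iK'$. We recall from \cite[Sections 2 and 3]{B} that the outer and inner radii of a positively oriented ring are
\[
\cosh R=\frac1{q\sn\gamma},\quad \tanh R=\dn\gamma,\quad \sinh r=\frac{\cn\gamma}{\sn\gamma},\qquad \gamma\in(0,K).
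\]
In particular $R>R_0$, where $\cosh R_0=1/q$. Two orthogonal rings $\gamma,\gamma'$ span a quadrilateral made of two right triangles. Its angle at the center of the first ring is
\[
\theta(\gamma,\gamma')=g(\gamma+\gamma')+g(\gamma-\gamma'),\qquad g(x)=\frac\pi2-\arg\sn\frac{x+iK'}2 .
\]
The function $g$ is odd, $g(2K)=\pi/2$, and $g'=\frac12(\dn+q\cn)$ takes values in $[\frac{1-q}2,\frac{1+q}2]$.

Let $N_1,\dots,N_k\ge0$ be even integers. Take the half-strips $S_s=[0,N_s]\times[0,\infty)$, the two half-strips of infinite width $S_0=(-\infty,0]\times[0,\infty)$ and $S_{k+1}=[0,\infty)^2$, and $k+1$ quadrants $Q_1,\dots,Q_{k+1}$. All are tiled by unit squares. Glue one boundary ray of $Q_s$ to the right side of $S_{s-1}$ and the other to the left side of $S_s$. The bases of the half-strips form the boundary of the resulting surface. Its double $\Sigma$ is a topological plane, and the former boundary is its \emph{mirror line}.

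The corners of the quadrants are the \emph{umbilics}. If $m$ corners coincide, the umbilic lies in $2m+4$ squares. It is \emph{simple} if $m=1$. Vertices at even distance from the umbilics are \emph{centers}, and the others are \emph{touching points}. Label the edges \emph{outer} and \emph{inner} so that the labels alternate around each square. There are two such labelings, and we fix either one. A \emph{line of $S_s$} is a vertical lattice line of the doubled strip, possibly one of its sides. We call $S_s$ outer or inner according to the label of its lines. These types alternate with $s$.

\begin{definition}
A \emph{ring pattern on $\Sigma$} assigns a number $\gamma_v\in(0,K)$ to each center $v$ so that
\begin{equation}\label{eq:ring}
\sum_{v'}\theta(\gamma_v,\gamma_{v'})=2\pi .
\end{equation}
The sum runs over the squares at $v$, and $v'$ is the vertex opposite to $v$.
\end{definition}

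Replace each square by the quadrilateral of its two rings, so that outer and inner edges become outer and inner radii. This gives a hyperbolic surface without cone points, which we develop into the hyperbolic plane. Let $d(v)$ be the number of diagonal steps from $v$ to the nearest umbilic.

\begin{theorem}\label{thm:exist}
There is exactly one ring pattern on $\Sigma$. It depends continuously on $q$ and satisfies $|K-\gamma_v|\le Kq^{d(v)}$. As $q\to0$, $\gamma_v\to2\pi/\deg v$.
\end{theorem}

\begin{proof}
For a bounded function $\gamma$, let $(\mathcal T\gamma)_v$ be the unique real solution $x$ of $\sum_{v'}\theta(x,\gamma_{v'})=2\pi$. The bounds on $g'$ give $|\partial_2\theta|\le q\,\partial_1\theta$. Hence $\mathcal T$ is a $q$-contraction in the supremum norm.

We have $\theta(0,\gamma')=0$, and $\theta(K,\gamma')\ge\pi/2$ for $\gamma'\in[0,K]$ with equality only at $\gamma'=K$. So $\mathcal T$ preserves the range $[0,K]$, and its fixed point has values in $(0,K]$. If $\gamma_v=K$, then $v$ is not an umbilic and $\gamma_{v'}=K$ at all neighbors. This is impossible by connectedness.

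The $j$-th iterate of the constant $K$ equals $K$ wherever $d(v)\ge j$, which gives the estimate. Continuity holds for fixed points of contractions, and the limit follows from $g(x)\to x/2$.
\end{proof}

\begin{theorem}\label{thm:polygon}
The pattern is embedded and fills the interior of an ideal polygon with $k+3$ vertices. The vertices are the ends of the outer lines, and of the mirror line where it is outer. The polygon is symmetric in the geodesic containing the mirror line.
\end{theorem}

\begin{proof}
Put $n=k+3$. For large even $\rho$, cut $S_0$, $S_{k+1}$ and the quadrants down to squares of side $\rho$, and cut the other half-strips at height $\rho$. The double is a disc with $2n$ straight sides of length $O(\rho)$, alternately outer and inner. Along these sides the turning angles and the lengths of the inner edges are exponentially small in $\rho$, and the corner angles tend to $\pi/2$. By the Gauss--Bonnet theorem the pattern has total area $(n-2)\pi$.

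Each side is met by a fixed ray of the opposite label, contained in a line of a strip or in the mirror line. An outer ray has edges longer than $R_0$ and summable turning angles, so it converges to an ideal point. An inner ray has finite length. Hence the inner sides converge to ideal points $p_1,\dots,p_n$. The outer sides meet a fixed compact set and their total turning tends to zero, so they converge to the geodesics $p_jp_{j+1}$.

A point off these geodesics therefore has as many preimages as the winding number of $p_1\dots p_n$ around it. So $(n-2)\pi$ is the sum of the signed areas of the $n-2$ ideal triangles $p_1p_jp_{j+1}$. All of them must be positively oriented. Thus the polygon is convex, and the winding number is $1$ inside and $0$ outside. The developing map is open, so it is a bijection onto the interior. The symmetry follows from uniqueness.
\end{proof}

All lines of an outer strip have the same two ends. For an inner strip $S_s$ with $1\le s\le k$, let $d_s$ be the distance between the geodesic joining the ends of $S_{s-1}$ and the geodesic joining the ends of $S_{s+1}$. These distances determine the polygon. Indeed, take the imaginary axis of the upper half-plane as the mirror. The vertices are then pairs $\pm x$ with consecutive ratios $e^{d_s}$, together with $0$ or $\infty$ where the mirror line is outer.

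\section{Lax representation}\label{sec:lax}

Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices, $U(\beta)=e^{i\beta\sigma_1}$ and $\mu=\pi/(4KK')$. With the theta functions of \cite{WW} put
\[
\phi(a)=\begin{pmatrix}\phi_1\\ \phi_2\end{pmatrix}=e^{\mu a^2/2}
\begin{pmatrix}\vartheta_4\\ \vartheta_1\end{pmatrix}\!\Bigl(\frac{\pi a}{2K}\Big|\frac{2iK'}K\Bigr),
\qquad
h_j(x)=e^{\mu x^2/4}\vartheta_j\Bigl(\frac{\pi x}{4K}\Big|\frac{iK'}K\Bigr).
\]
The standard shift and Landen formulas give
\begin{gather}
\phi(-a)=\sigma_3\phi(a),\qquad \phi(a\pm2iK')=\pm i\sigma_1\phi(a),\notag\\
\phi(a+2K)=e^{2\mu K(a+K)}\sigma_3\phi(a),\label{eq:shift}\\
\det(\phi(a),\phi(b))=h_1(b-a)h_2(a+b),\qquad E:=\frac{\phi_2}{\phi_1}=\frac{q\sn}{1+\dn}.\label{eq:det}
\end{gather}
Writing $\sn$ as a quotient of theta functions in the definition of $g$, we find
\begin{equation}\label{eq:hg}
\frac{h_1(x+iK')}{h_1(x-iK')}=-e^{-ig(x)},\qquad \frac{h_2(x+iK')}{h_2(x-iK')}=e^{i(g(2K-x)-\pi/2)}.
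\end{equation}
Note that $E^2=(1-\dn)/(1+\dn)$ and $E(\zeta+2iK')=1/E(\zeta)$. Also $|E|\le1$ for $|\Im\zeta|\le K'$, with strict inequality inside this strip.

For $|\nu|<K$ define a matrix by its two columns:
\[
A(\nu,\zeta)=\sqrt{\frac{h_2(0)}{h_2(2\nu)}}\;\frac{\bigl(\phi(\nu+\zeta)+\phi(\nu-\zeta),\ \phi(\nu+\zeta)-\phi(\nu-\zeta)\bigr)}{2\phi_1(\zeta)} .
\]
It is holomorphic for $|\Im\zeta|<2K'$. By \eqref{eq:shift} and \eqref{eq:det},
\begin{equation}\label{eq:A}
\begin{aligned}
\det A&=E(\zeta),& A(\nu,\zeta\pm2iK')&=\sigma_1A(\nu,\zeta)\sigma_1/E(\zeta),\\
A(0,\zeta)&=\diag(1,E(\zeta)),\quad& A(\nu,\zeta+2K)&=\sigma_3A(\nu,\zeta)e^{2\mu K\nu\sigma_1}.
\end{aligned}
\end{equation}

Consider a part of $\Sigma$ that is identified with a part of the square grid, and put $\nu_v=K-\gamma_v$. An edge $e$ leaving a center $v$ has a lattice direction $\alpha_e=j\pi/2$. It also has a direction $\psi_e$ in the hyperbolic plane, measured in a frame at $v$. Both increase by $2\pi$ around $v$, so $\beta_e=(\alpha_e-\psi_e)/2$ is well defined up to one additive constant at each center. Define the transport along $e$ as
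\[
B_e(\zeta)=A(\nu_v,\zeta-ijK')\,U(\beta_e),
\]
and the transport along the reversed edge as $B_e^{-1}$.

\begin{theorem}\label{thm:flat}
This connection is flat for every $\zeta$.
\end{theorem}

\begin{proof}
A quarter turn of the grid only shifts $\zeta$. So consider the square with centers $\gamma$ at $(0,0)$ and $\gamma'$ at $(1,1)$, and let $\theta,\theta'$ be its angles at these centers. Put $b=(\pi/2-\theta)/2$ and $b'=(\pi/2-\theta')/2$. We must show that
\begin{equation}\label{eq:square}
A(\nu',\zeta+iK')^{-1}A(\nu,\zeta)=U(b')\,A(\nu',\zeta-2iK')^{-1}A(\nu,\zeta-iK')\,U(b).
\end{equation}
By \eqref{eq:A}, the product of the two middle factors on the right is proportional to $\sigma_1A(\nu',\zeta)^{-1}A(\nu,\zeta+iK')\sigma_1$.

Pass to the eigenbasis $(1,\epsilon)^T$ of $\sigma_1$, where $\epsilon=\pm1$. In this basis the left side of \eqref{eq:square} and $A(\nu',\zeta)^{-1}A(\nu,\zeta+iK')$ are proportional to the matrices with entries
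\begin{align*}
X_{\epsilon'\epsilon}&=\epsilon'h_1\bigl(\nu'-\nu-(\epsilon+\epsilon')\zeta-\epsilon'iK'\bigr)\,h_2\bigl(\nu+\nu'+(\epsilon-\epsilon')\zeta-\epsilon'iK'\bigr),\\
\tilde X_{\epsilon'\epsilon}&=\epsilon'h_1\bigl(\nu'-\nu-(\epsilon+\epsilon')\zeta-\epsilon iK'\bigr)\,h_2\bigl(\nu+\nu'+(\epsilon-\epsilon')\zeta+\epsilon iK'\bigr).
\end{align*}
The factors containing $\zeta$ cancel in $X_{\epsilon'\epsilon}/\tilde X_{\epsilon'\epsilon}$. By \eqref{eq:hg} this quotient is $e^{i\epsilon(\pi/2-g(\gamma+\gamma'))}$ if $\epsilon'=\epsilon$, and $-e^{-i\epsilon g(\gamma-\gamma')}$ if $\epsilon'=-\epsilon$. In both cases it equals $\epsilon\epsilon'e^{i(\epsilon b+\epsilon'b')}$.

This proves \eqref{eq:square} up to a scalar. The two sides have equal determinants, so the scalar is $\pm1$. It is $1$ for $\nu=\nu'=0$, and hence always.
\end{proof}

\begin{proposition}\label{prop:frame}
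Let the horizontal edges be outer. At $\zeta=K$ the connection is projectively gauge equivalent to the frame connection of the ring pattern. The gauge tends to the identity at infinity.
\end{proposition}

\begin{proof}
The function $\chi(\nu)=e^{-\mu K\nu}\phi(\nu+K)$ is real on $\R$. By \eqref{eq:shift} it satisfies $\chi(\nu+2iK')=\sigma_1\chi(\nu)$ and $\phi(\nu-K)=e^{-\mu K\nu}\sigma_3\chi(\nu)$. Since $E(K+\nu)=E(\gamma)=e^{-R}$, we get
\[
A(\nu,K)\,e^{-\mu K\nu\sigma_1}\propto\diag(1,e^{-R})\propto e^{R\sigma_3/2}.
\]
Next, $\chi(\nu-iK')$ has the form $(a,\bar a)^T$, where $\bar a/a=E(\gamma+iK')=\sn\gamma+i\cn\gamma$. Therefore
\[
A(\nu,K-iK')\,e^{-\mu K\nu\sigma_1}\propto\Re a-\sigma_2\Im a\propto1+\frac{\cn\gamma}{1+\sn\gamma}\,\sigma_2\propto e^{r\sigma_2/2}.
\]
The other two directions follow from \eqref{eq:A}. If $l_e$ denotes the hyperbolic length of $e$, the result is
\[
B_e(K)^{-1}\propto e^{-\mu K\nu\sigma_1}\,U(\psi_e/2)\,e^{-l_e\sigma_3/2}\,U(-\alpha_e/2).
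\]
The first factor is a gauge transformation at $v$. The others are isometries of the half-plane $\Re z>0$ with base point $1$. They turn a frame by $\psi_e$, move it forward by $l_e$, and turn it back by $\alpha_e$.
\end{proof}

\section{Transmission coefficients and their functional equations}\label{sec:T}

Write $X^\sharp=\sigma_3X^T\sigma_3$. This operation reverses products and preserves the upper left entry. By \eqref{eq:A} we have $A(\nu,\zeta\pm2iK')^{-1}=A(\nu,\zeta)^\sharp$. So the transport along any edge traversed in direction $j\pi/2$ has determinant $E(\zeta-ijK')$. If we normalize $\beta_e=0$ for one edge at each center, Theorem~\ref{thm:exist} shows that this transport equals
\begin{equation}\label{eq:vac}
\diag\bigl(1,E(\zeta-ijK')\bigr)+O(q^{d(v)-1}).
\end{equation}
Let $T(z\to z')$ denote the transport from $z$ to $z'$, and let $e_1=(1,0)^T$.

\begin{lemma}\label{lem:limit}
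Consider a ray or a quadrant in $\Sigma$ with vertex $z$. Suppose that $|E(\zeta-ijK')|\le1$ for each of its outward directions $j$. Then $e_1^TT(z\to z')$ has a limit as $z'\to\infty$ in it. If the condition holds for the inward directions instead, then $T(z'\to z)e_1$ has a limit.
\end{lemma}

\begin{proof}
Along outward paths the errors in \eqref{eq:vac} are uniformly summable. So the transports along such paths are bounded, and $e_1^TT(z'\to z'')=e_1^T+o(1)$ as $z'\to\infty$. Any two distant vertices are joined by outward paths to a common vertex $z''$. By flatness the Cauchy criterion holds. The second claim is proved in the same way.
\end{proof}

Orient a line of $S_s$, and let $v_j$ be its consecutive centers. Let $\Theta_j$ be the hyperbolic angle on its left at $v_j$. If the line is given the direction $0$, the transport through $v_j$ is
\[
L_j=A(\nu_{v_j},\zeta)\,U\Bigl(\frac{\Theta_j-\pi}2\Bigr)A(\nu_{v_j},\zeta)^\sharp .
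\]
We use this formula at umbilics too.

\begin{definition}
The \emph{transmission coefficient} of $S_s$ is
\[
W_s(\zeta)=\lim_{j\to\infty}e_1^TL_j\cdots L_{-j}\,e_1,\qquad|\Im\zeta|\le K'.
\]
\end{definition}

By \eqref{eq:vac} the limit exists. It is continuous in $(\zeta,q)$ and holomorphic inside the strip. Reversing the line replaces $\Theta_j$ by $2\pi-\Theta_j$ and $L_j$ by $L_j^\sharp$, so the limit does not change. A shift of $\zeta$ by $2K$ conjugates each $L_j$ by $\sigma_3$, so $W_s$ is $2K$-periodic.

Two lines of $S_s$ give the same limit. This follows from flatness, because the transport across the strip tends to a matrix $\diag(1,*)$ at both ends. In $S_0$ and $S_{k+1}$ the line can be moved to infinity, and so $W_0=W_{k+1}=1$.

\begin{theorem}\label{thm:T}
For $1\le s\le k$, the function $W_s$ extends holomorphically to $|\Im\zeta|<2K'$. For $|\Im\zeta|<K'$,
\begin{equation}\label{eq:T}
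W_s(\zeta+iK')\,W_s(\zeta-iK')=1+E(\zeta)^{N_s}W_{s-1}(\zeta)\,W_{s+1}(\zeta).
\end{equation}
\end{theorem}

\begin{proof}
The pieces $Q_s,S_s,Q_{s+1}$ and their mirror images form a plane slit along $(-\infty,0]$ and $[N_s,\infty)$. The banks of the left slit form a line of $S_{s-1}$, and those of the right slit form a line of $S_{s+1}$. At the tip of a slit both banks have the same lattice direction. So $\beta_e$ jumps by $-\Theta/2$ when we cross the slit counterclockwise, where $\Theta$ is the hyperbolic angle of the omitted sector. This description also applies when $N_s=0$.

Let $x_\pm=\lim T(z'\to0)e_1$ along the upper and lower banks of the left slit. Let $y_\pm=\lim e_1^TT(N_s\to z')$ along the banks of the right slit. Put
\[
P_{ab}=y_a\,T(0\to N_s)\,x_b,\qquad a,b=\pm .
\]
These functions are holomorphic for $|\Im\zeta|<K'$. The path defining $P_{++}$ bounds the upper half-plane and can be moved to infinity. Hence $P_{++}=1$, and likewise $P_{--}=1$.

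For $0\le\Im\zeta<K'$, apply Lemma~\ref{lem:limit} in the lower left and upper right quadrants at the origin. It replaces the path defining $P_{+-}$ by the upward vertical line, so $P_{+-}=W_s(\zeta-iK')$. Similarly $P_{-+}=W_s(\zeta+iK')$ for $-K'<\Im\zeta\le0$. These identities give the extension of $W_s$. They also show that $\det P=1-W_s(\zeta+iK')W_s(\zeta-iK')$.

We now compute $\det P$ from its three factors. The middle one has determinant $E^{N_s}$. Write $x_\pm=U(-\beta_\pm)\hat x_\pm$, where $\beta_\pm$ are the values on the two banks at the tip, so that $\beta_+-\beta_-=\Theta/2$. Run through the line of $S_{s-1}$ from the lower bank to the upper bank. The omitted sector lies on its left, and thus
\[
W_{s-1}=\hat x_+^T\sigma_3\,U\Bigl(\frac{\Theta-\pi}2\Bigr)\hat x_- .
\]
Since $U(\pi/2)=i\sigma_1$ and $\det(x,\sigma_1y)=x^T\sigma_3y$, we obtain
\[
\det(x_+,x_-)=\det\bigl(\hat x_+,U(\Theta/2)\hat x_-\bigr)=iW_{s-1}.
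\]
For the right slit, rotate the picture by $\pi$ and apply $\sharp$. The rotation exchanges the banks, and $\sharp$ contributes a factor $\det\sigma_3=-1$. So the rows $y_+,y_-$ have determinant $iW_{s+1}$. Altogether $\det P=-E^{N_s}W_{s-1}W_{s+1}$.
\end{proof}

\section{Exact solution}\label{sec:solution}

Equation \eqref{eq:T} has many solutions. We single out the geometric one by showing that it has no zeros in the strip $\mathcal S=\{|\Im\zeta|\le K'\}$.

Call a function \emph{admissible} if it is $2K$-periodic, continuous on $\mathcal S$ and holomorphic inside. The expansion
\[
\dn x=\frac\pi{2K}\sum_{n\in\mathbb Z}\frac{e^{in\pi x/K}}{\cosh(n\pi K'/K)}
\]
shows that every admissible $w$ satisfies, for real $x$,
\begin{equation}\label{eq:inv}
w(x)=\frac1{2\pi}\int_0^{2K}\dn(x-y)\bigl(w(y+iK')+w(y-iK')\bigr)\,dy .
\end{equation}

Given continuous $2K$-periodic functions $D_1,\dots,D_k\ge0$ on $\R$, consider the system
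\begin{equation}\label{eq:fix}
w_s(x)=\frac1{2\pi}\int_0^{2K}\dn(x-y)\log\bigl(1+D_se^{w_{s-1}+w_{s+1}}\bigr)(y)\,dy,
\end{equation}
where $w_0=w_{k+1}=0$. The kernel is positive and has mass $\frac12$. Moreover $|Y/(1+Y)|\le1$ when $\Re Y\ge0$. So on bounded functions with $|\Im w_s|\le\pi/4$, the right side has Lipschitz constant $\cos\frac\pi{k+1}<1$ in the norm $\max_s\|w_s\|_\infty/\sin\frac{\pi s}{k+1}$. It maps real functions to nonnegative ones. Hence \eqref{eq:fix} has exactly one solution with $|\Im w_s|\le\pi/4$, and this solution is real and nonnegative.

\begin{lemma}\label{lem:deform}
Let $q$, the functions $D_s\ge0$ and admissible functions $W_1,\dots,W_k$ depend continuously on a parameter $t$ in an interval. Assume that
\[
W_s(x+iK')W_s(x-iK')=1+D_s(x)W_{s-1}(x)W_{s+1}(x),\qquad x\in\R,
\]
with $W_0=W_{k+1}=1$. Call $t$ \emph{regular} if every $W_s$ has no zeros in $\mathcal S$ and satisfies $|\arg W_s|<\pi/4$ on $\R$. If one $t$ is regular, then all are, and $\log W_s$ is the real solution of \eqref{eq:fix}.
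\end{lemma}

\begin{proof}
Let $t$ be regular. Then $w_s=\log W_s$ is admissible, and
\[
w_s(x+iK')+w_s(x-iK')=\log(1+D_sW_{s-1}W_{s+1})(x)+2\pi in_s
\]
for an integer $n_s$. The mean of the left side is twice the mean of $w_s$ on $\R$. Taking imaginary parts gives $|2\pi n_s|<\pi$, so $n_s=0$. By \eqref{eq:inv}, $w$ solves \eqref{eq:fix}. It is therefore the real solution, and $W_s\ge1$ on $\R$.

The set of regular values is clearly open. At a limit of regular values we still have $W_s\ge1$ on $\R$. The functional equation then excludes zeros on $\partial\mathcal S$, and Hurwitz's theorem excludes zeros inside. So the set is also closed.
\end{proof}

\begin{theorem}\label{thm:main}
For all $q\in(0,1)$ and all even $N_1,\dots,N_k\ge0$, the transmission coefficients have no zeros in $\mathcal S$. They form the unique bounded positive solution of \eqref{eq:TBA}. For each inner strip $S_s$ with $1\le s\le k$,
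\begin{equation}\label{eq:d}
\sinh\frac{d_s}2=Y_s(K)^{-1/2}.
\end{equation}
\end{theorem}

\begin{proof}
We apply Lemma~\ref{lem:deform} with $t=q$ and $D_s=E^{N_s}$. It suffices to show that small $q$ are regular.

As $q\to0$ we have $K\to\pi/2$ and $K'\to\infty$. The theta series then give
\[
\hat A:=A(\nu,\zeta)\,e^{-\mu\nu\zeta\sigma_1}\longrightarrow(\cos\nu)^{-1/2}e_1e_1^T,\qquad E(\zeta)\to0 .
\]
The convergence is uniform for $|\Im\zeta|\le K'/2$ and $\nu$ in compact subsets of $(-\frac\pi2,\frac\pi2)$. The same holds for the derivative in $\nu$. The matrix $L_j$ does not change if $A$ is replaced by $\hat A$. By Theorem~\ref{thm:exist} it therefore tends to $e_1e_1^T$, unless $v_j$ is an umbilic. At an umbilic of degree $2m$ every angle $\theta$ tends to $\pi/m$. If $2l$ squares lie on the left of the line, where $0<l<m$, the limit of $L_j$ is
\[
\frac{\sin(l\pi/m)}{\sin(\pi/m)}\,e_1e_1^T .
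\]
The tails of the product are controlled uniformly by \eqref{eq:vac}. So each $W_s$ tends to a positive constant, uniformly for $|\Im\zeta|\le K'/2$.

For small $q$ the right side of \eqref{eq:T} thus has no zeros in $|\Im\zeta|\le K'/2$. Hence $W_s$ has none in $K'/2\le|\Im\zeta|\le K'$ either, and $q$ is regular. This proves \eqref{eq:TBA}.

Now let $S_s$ be inner and $\zeta=K$. We use the slit plane of Theorem~\ref{thm:T}, whose horizontal edges are outer. Since $|E(K)|<1$, the transports from infinity along the left banks converge to the rank one matrices $x_\pm e_1^T$. By Proposition~\ref{prop:frame}, the vectors $x_\pm$ represent the ideal ends of these banks. In the same way the kernels of $y_\pm$ represent the ends of the right banks. Place these four points at $\pm a$ and $\pm b$ in the upper half-plane model, with $b/a=e^{d_s}$. Their cross-ratio is
\[
\frac{2a\cdot2b}{(b-a)^2}=\Bigl|\frac{\det P}{P_{++}P_{--}}\Bigr|=Y_s(K),
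\]
which is \eqref{eq:d}.
\end{proof}

\noindent{\em Remark.} For $k=1$ the result is explicit: $\sinh(d_1/2)=e^{N_1R_0/2}$. In general the iteration of \eqref{eq:TBA} converges geometrically, at a rate independent of $q$ and of the $N_s$.

\section{Ring patterns and the Andrews--Baxter--Forrester model}\label{sec:ABF}

Let $L\ge3$ and $\lambda=\pi/(L+1)$. Let $\vartheta$ be the function $\vartheta_1$ with nome
\[
p=e^{-\lambda K/K'} .
\]
The ABF model \cite{ABF} places heights $1,\dots,L$ on the vertices of the square grid, with adjacent heights differing by one. A face with heights $a,b,c,d$, listed counterclockwise from the lower left corner, has weight
\[
w(a,b,c,d\,|\,u)=\begin{cases}
\vartheta(\lambda-u)/\vartheta(\lambda),&a=c,\ b\ne d,\\[2pt]
\dfrac{\sqrt{\vartheta(a\lambda)\vartheta(c\lambda)}}{\vartheta(b\lambda)}\,\dfrac{\vartheta(u)}{\vartheta(\lambda)},&a\ne c,\ b=d,\\[8pt]
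\vartheta\bigl(b\lambda+(a-b)u\bigr)/\vartheta(b\lambda),&a=c,\ b=d.
\end{cases}
\]
The weights are positive for $0<u<\lambda$. This is the ordered regime III.

Let $N\ge2$ be even. The transfer matrix between periodic rows $\mathbf a,\mathbf a'$ of length $N$ is
\[
\mathbf T(v)_{\mathbf a\mathbf a'}=\prod_{j=1}^Nw\bigl(a_j,a_{j+1},a'_{j+1},a'_j\,\big|\,\tfrac\lambda2+v+(-1)^jt\bigr).
\]
The homogeneous model is the case $t=0$. The staggering $t\in[0,\lambda/2]$ is needed only in the proof. Put
\[
f(v)=\Bigl(\frac{\vartheta(t+v)\vartheta(t-v)}{\vartheta(\lambda)^2}\Bigr)^{N/2},\qquad
F_s(v)=f\bigl(v+\tfrac{s+1}2\lambda\bigr)f\bigl(v-\tfrac{s+1}2\lambda\bigr).
\]

We use the fusion hierarchy and its closure \cite{BR,KP}; see also \cite{KNS}. Fusion is performed column by column, so it allows a separate shift of $u$ in each column. The statement is as follows. There are mutually commuting entire matrix functions $\mathbf T_0=f\cdot\mathbf 1$, $\mathbf T_1=\mathbf T$, $\mathbf T_2,\dots,\mathbf T_{L-1}$, continuous in $t$, with
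\begin{equation}\label{eq:fusion}
\mathbf T_s(v+\tfrac\lambda2)\mathbf T_s(v-\tfrac\lambda2)=F_s(v)\mathbf 1+\mathbf T_{s-1}(v)\mathbf T_{s+1}(v),\qquad1\le s\le L-2 .
\end{equation}
Moreover $\mathbf T_{L-1}(v)$ is $\pm f(v+\pi/2)$ times the height reversal $a\mapsto L+1-a$. All the $\mathbf T_s$ have the same quasi-periodicity as $f$.

For $t<\lambda/2$ the matrix $\mathbf T(0)$ is nonnegative. It is irreducible, because its support is symmetric and repeated steps lower any row to one with heights in $\{1,2\}$. So its Perron--Frobenius vector is a common eigenvector of all $\mathbf T_s(v)$. Let $\Lambda_s(v)$ be the eigenvalues.

We identify the spectral parameters by
\[
v=\frac{\lambda\zeta}{2iK'} .
\]
The shifts $v\pm\lambda/2$ then become $\zeta\pm iK'$. With $G(v)=\exp\bigl(NK'v^2/(\lambda K)\bigr)$, the functions $Gf$ and $G\Lambda_s$ are $2K$-periodic in $\zeta$.

For $1\le s\le L-2$, the function $F_s$ is positive for real $\zeta$. By \eqref{eq:inv}, applied to logarithms, there is a unique $\kappa_s$ with the following properties. It is positive for real $\zeta$, the product $G\kappa_s$ is admissible without zeros, and
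\[
\kappa_s(v+\tfrac\lambda2)\,\kappa_s(v-\tfrac\lambda2)=F_s(v).
\]
For $t=0$, $\kappa_s$ is the $N$-th power of a function independent of $N$. It is the usual bulk term given by the inversion relation.

\begin{theorem}\label{thm:ABF}
Let $k=L-2$ and $(N_1,\dots,N_k)=(N,0,\dots,0)$. Thus $\Sigma$ has two umbilics, of degrees $6$ and $2L$, at distance $N$. The transmission coefficients of the ring pattern and the eigenvalues of the homogeneous ABF model are related by
\[
W_s(\zeta)=\frac{\Lambda_s(v)}{\kappa_s(v)},\qquad\zeta\in\mathcal S,\quad1\le s\le L-2 .
\]
In particular, the ideal $(L+1)$-gon filled by the pattern is given by
\[
\coth^2\frac{d_s}2=\frac{\Lambda_s(v_0+\frac\lambda2)\,\Lambda_s(v_0-\frac\lambda2)}{F_s(v_0)},\qquad v_0=\frac{\lambda K}{2iK'} .
\]
\end{theorem}

\begin{proof}
We first solve the model at $t=\lambda/2$. The spectral parameters in $\mathbf T(0)$ then alternate between $0$ and $\lambda$, where
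\[
w|_{u=0}=\delta_{ac},\qquad w|_{u=\lambda}=\delta_{bd}\frac{\sqrt{\vartheta(a\lambda)\vartheta(c\lambda)}}{\vartheta(b\lambda)} .
\]
Hence $\mathbf T(0)=\sum_a\xi_a\eta_a^T$. Here $\xi_a$ is supported on the rows whose odd entries all equal $a$, and has the value $\prod_{j\text{ even}}\sqrt{\vartheta(a_j\lambda)/\vartheta(a\lambda)}$ there. The vector $\eta_a$ is defined in the same way with the parities exchanged. The product $\eta_a^T\xi_b$ is $1$ if $|a-b|=1$ and $0$ otherwise.

So the nonzero spectrum of $\mathbf T(0)$ is that of the path with $L$ vertices. Its largest eigenvalue $2\cos\lambda$ is algebraically simple. It follows that the $\Lambda_s$ are continuous in $t$ on all of $[0,\lambda/2]$.

Still at $t=\lambda/2$, put
\[
H_s(v)=\Bigl(\vartheta\bigl(\tfrac{s+1}2\lambda+v\bigr)\vartheta\bigl(\tfrac{s+1}2\lambda-v\bigr)\big/\vartheta(\lambda)^2\Bigr)^{N/2}.
\]
Then $H_0=f$ and $H_s(v+\frac\lambda2)H_s(v-\frac\lambda2)=H_{s-1}H_{s+1}=F_s$, so $\kappa_s=H_s$. The right side of \eqref{eq:fusion} for $s=1$ vanishes to order $N/2$ at $v=\pm\lambda/2$. Since $\Lambda_1(0)\ne0$, the function $\Lambda_1$ vanishes to order $N/2$ at $\pm\lambda$. Thus $\Lambda_1/H_1$ is elliptic without poles, and it equals its value $2\cos\lambda$ at $0$. Now \eqref{eq:fusion} gives by induction
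\begin{equation}\label{eq:base}
\Lambda_s=\frac{\sin(s+1)\lambda}{\sin\lambda}\,H_s,\qquad0\le s\le L-1 .
\end{equation}

For general $t$ put $\kappa_0=f$ and $\kappa_{L-1}=\Lambda_{L-1}=\pm f(v+\pi/2)$. For real $\zeta$ we have $\kappa_0\ge0$. We also have $\kappa_{L-1}>0$ there, by \eqref{eq:base} and continuity. So the functions $\Lambda_s/\kappa_s$ satisfy the hypotheses of Lemma~\ref{lem:deform} with
\[
D_s=\kappa_{s-1}\kappa_{s+1}/F_s\ge0 .
\]
The value $t=\lambda/2$ is regular by \eqref{eq:base}. Hence $\log(\Lambda_s/\kappa_s)$ is the real solution of \eqref{eq:fix} at $t=0$ as well.

It remains to compute $D_s$ at $t=0$. It is $2K$-periodic and satisfies $D_s(\zeta+iK')D_s(\zeta-iK')=1$ for real $\zeta$. It has no zeros or poles in $\mathcal S$, except that $D_1$ has zeros of order $N$ at $2K\mathbb Z$. The function $E^{N_s}$ has the same properties. The quotient is positive on $\R$, and \eqref{eq:inv} applied to its logarithm gives $D_s=E^{N_s}$. Both claims now follow from Theorem~\ref{thm:main}.
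\end{proof}

\noindent{\em Remark.} Thick rings, $q\to0$, correspond to zero temperature, $p\to1$. The circle pattern limit $q\to1$ corresponds to the critical point $p=0$.

\section{Smooth limit. Harmonic maps and their polygons}\label{sec:smooth}

Let $P$ be a real polynomial of degree $k+1$ with simple real zeros $z_1<\dots<z_{k+1}$, and put
\[
m_s=\int_{z_s}^{z_{s+1}}\sqrt{|P|}\,dz .
\]
With the metric $|P||dz|^2$, the plane is the surface $\Sigma$ of Section~\ref{sec:patterns} with real widths $m_s$. We call a direction outer if $P\,dz^2>0$ on it.

We use the following known facts \cite{WA,HTTW,DW}. Up to isometry there is a unique orientation preserving harmonic map with Hopf differential $\frac14P\,dz^2$ and complete holomorphic energy metric. It is a diffeomorphism onto an ideal $(k+3)$-gon, whose vertices are the ends of the outer trajectories. In the coordinate $x+iy=\int\sqrt P\,dz$, the induced metric is
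\[
\cosh^2u\,dx^2+\sinh^2u\,dy^2,\qquad\Delta u=\sinh u\cosh u .
\]
The function $u+\frac12\log|P|$ is smooth and depends continuously on $P$. At flat distance at least $1$ from the zeros, $u$ and $\nabla u$ decay exponentially in that distance, uniformly in $P$. By uniqueness the polygon is symmetric, so the distances $d_s$ are defined as before.

\begin{theorem}\label{thm:smooth}
Let $W_s$ be the unique bounded positive solution of
\begin{equation}\label{eq:smoothTBA}
\log W_s(x)=\frac1{2\pi}\int_\R\frac{\log(1+Y_s(y))}{\cosh(x-y)}\,dy,\qquad Y_s=e^{-m_s\cosh}\,W_{s-1}W_{s+1},
\end{equation}
with $W_0=W_{k+1}=1$. Then the polygon of the harmonic map is given by
\[
\sinh\frac{d_s}2=Y_s(0)^{-1/2}.
\]
If $q\to1$ and $N_sR_0\to m_s$, the polygons of the ring patterns with the same labeling converge to it, up to isometry.
\end{theorem}

\begin{proof}
Define parallel transport in the direction $j\pi/2$ by $T'=\mathcal A(\zeta-ij\pi/2)T$, where
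\[
\mathcal A(\zeta)=\tfrac12\bigl(\cosh u\cosh\zeta\,\sigma_3+i\sinh u\sinh\zeta\,\sigma_2+i\,\partial_nu\,\sigma_1-\cosh\zeta\bigr)
\]
and $n$ is the left normal. A direct computation shows that flatness is equivalent to the equation for $u$. When the $x$-direction is outer, $\zeta=0$ gives the frame equation of the harmonic map. Reversing a line replaces $\mathcal A$ by $\mathcal A^\sharp$. For $u=0$ we get $\mathcal A=\diag(0,-\cosh\zeta)$.

Near a zero of $P$ we have $u=-\frac13\log\rho+(\text{a smooth function of }z)$, where $\rho$ is the flat distance to the zero. So $\mathcal A$ is integrable along rays into the zero. The transport along a small arc of flat angle $\alpha$ tends to $U(\alpha/6)=U((\alpha-\psi)/2)$, where $\psi=2\alpha/3$ is the angle in the $z$-plane. This is the rule used at centers in Section~\ref{sec:lax}.

The arguments of Section~\ref{sec:T} therefore apply with $K'=\pi/2$ and $E=e^{-\cosh\zeta}$, with periodicity omitted. They give transmission coefficients satisfying \eqref{eq:T}, with $m_s$ in place of $N_s$. The last paragraph of the proof of Theorem~\ref{thm:main}, used at $\zeta=0$, gives the formula for $d_s$.

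It remains to show that these coefficients solve \eqref{eq:smoothTBA}. Replace $P$ by $t^2P$ with $t\ge1$, and use the middle line of $S_s$. For $\Re\zeta\ge0$, the gauge $e^{u\sigma_1/2}$ transforms $\mathcal A$ into
\[
\diag(0,-\cosh\zeta)+\tfrac12(u'+i\partial_nu)\,\sigma_1+\tfrac14e^{-\zeta}\sigma_3\bigl(e^{-2u\sigma_1}-1\bigr).
\]
For $\Re\zeta\le0$ we use $e^{-u\sigma_1/2}$ in the same way. Expand the transport in powers of the last two terms, noting that $\Re\cosh\zeta\ge0$ in $\mathcal S$. This shows that $W_s\to1$ uniformly in $\mathcal S$ as $t\to\infty$.

The middle term is off-diagonal. So the same expansion and the Riemann--Lebesgue lemma show that $W_s\to1$ as $|\Re\zeta|\to\infty$ in $\mathcal S$, locally uniformly in $t$. With this decay in place of periodicity, \eqref{eq:inv} holds on $\R$ with the kernel $1/\cosh$. The contraction estimate and the proof of Lemma~\ref{lem:deform} are unchanged. Large $t$ are regular, hence so is $t=1$. This proves \eqref{eq:smoothTBA}.

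Finally let $q\to1$, and shift the variable in \eqref{eq:TBA} by $K$. The kernel $\dn$, restricted to $[-K,K]$, tends to $1/\cosh$ pointwise. Both have integral $\pi$, so the convergence holds in $L^1(\R)$. Since $\tanh R_0=q':=\sqrt{1-q^2}$,
\[
E(K+x)^{N_s}=\exp\Bigl(-N_s\operatorname{artanh}\frac{q'}{\dn x}\Bigr)\longrightarrow e^{-m_s\cosh x}.
\]
This is uniform on $[-K,K]$ by monotonicity in $|x|$. The functions $Y_s$ of \eqref{eq:smoothTBA} decay at infinity. So its solution, restricted to $[-K,K]$, satisfies \eqref{eq:TBA} up to a uniform error $o(1)$. The contraction constant does not depend on $q$. Hence the lattice values $Y_s(K)$ tend to the smooth values $Y_s(0)$, and the distances $d_s$ converge.
\end{proof}

\end{document}
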